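# Oka's Theorem and Cartan's Theorems in Banach Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the structure sheaf of an infinite dimensional complex Banach space is never coherent. In fact the only coherent sheaf over such a space is $0$. Every such space contains an irreducible analytic subset of codimension two, defined by finitely many entire functions, whose ideal sheaf is not finitely generated and violates Cartan's Theorems A and B. Holomorphic functions on this set need not extend to the ambient space. For sheaves and sets defined by polynomials, on the other hand, finite generation holds in every Banach space, and Cartan's theorems hold in spaces with an unconditional basis.

## 1. Introduction

Finite dimensional analytic geometry rests on the theorems of Oka and Cartan. The relations among finitely many holomorphic functions form a locally finitely generated sheaf, and so do the germs that vanish on an analytic set. Over a pseudoconvex set these sheaves are generated by their sections and have no higher cohomology. In Banach spaces one also meets sheaves of infinite rank, and to handle them Lempert and Patyi introduced cohesive sheaves [LP]. Lempert then showed in [L2] that over $\mathbb C^n$ the new theory contains the old: the sheaves $\mathcal O^F$ of Banach space valued germs are flat, and coherent sheaves are cohesive.

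This leaves open what becomes of the classical theorems when the space is infinite dimensional but the data are finite. The Introduction of [LP] records that coherence of the structure sheaf was not known in any infinite dimensional Banach space. Whether Cartan's theorems extend to ideal sheaves of analytic sets was the question of [L1]. In spaces with an unconditional basis, Theorem B holds for smooth complete intersections by Patyi [P], and both theorems hold for direct submanifolds by [LP]. The Appendix of [LP] has analytic sets whose ideal sheaves are not cohesive, but they are regarded there as pathological. For sets defined by finitely many equations one could expect better, since by the work of Ramis [R] and Mazet [Ma] their local geometry is much as in $\mathbb C^n$.

We settle both questions, in the negative and in all infinite dimensional spaces at once. The results are Theorems 3.1, 3.2, and 3.3. The first gives three entire functions whose sheaf of relations is not finitely generated, is not cohesive, and satisfies neither Theorem A nor Theorem B. Thus, even in Hilbert space, Cartan's theorems cannot hold for any class of sheaves that contains $\mathcal O$ and is closed under finite sums and kernels. The second says that there are no coherent sheaves other than $0$, and that the flatness theorem of [L2] characterizes finite dimensional spaces. The third produces an irreducible analytic set of codimension two from which holomorphic functions do not extend.

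Theorems 3.4 and 3.5 show what does survive. The failure is transcendental: for polynomial data, with arbitrary singularities, the classical theorems remain true. And for holomorphic data, relations are finitely generated outside a set of infinite codimension.

Both halves draw on work around Stillman's conjecture. Ideals with three generators can have complicated syzygies [Br]. Our building block is McCullough's ideal $(x^3,y^3,ax^2+bxy+cy^2)$ from [Mc]; related families are in [BMN]. We substitute this ideal into itself infinitely often, and at each step perturb the generators so as to control radii of convergence. The positive result on polynomials uses the form that Erman, Sam, and Snowden [ESS] gave to the small subalgebra principle of Ananyan and Hochster [AH].

## 2. Sheaves and resolutions, an overview

Here we collect what we need from [LP] and from commutative algebra. Throughout, $X,E,F$ are complex Banach spaces and $\Omega\subset X$ is open. The sheaves $\mathcal O^F$ of $F$-valued holomorphic germs are called plain, and $\mathcal O=\mathcal O^{\mathbb C}$. A homomorphism $\mathcal O^E\to\mathcal O^F$ is plain if it is induced by a holomorphic $\operatorname{Hom}(E,F)$-valued function. An $\mathcal O$-module $\mathcal A$ is coherent if it is locally finitely generated, and so is the kernel of every homomorphism $\mathcal O^{\oplus p}|U\to\mathcal A|U$.

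We need cohesion only for subsheaves $\mathcal S\subset\mathcal O^{\oplus p}$, with the analytic structure they inherit. Thus $\mathbf{Hom}(\mathcal O^E,\mathcal S)$ consists of the germs of plain homomorphisms with image in $\mathcal S$. A complete resolution of $\mathcal S$ is a sequence $\cdots\to\mathcal O^{F_2}\to\mathcal O^{F_1}\to\mathcal S\to0$ of plain homomorphisms that becomes exact when $\Gamma(U,\mathbf{Hom}(\mathcal O^E,\cdot))$ is applied, for every $E$ and every pseudoconvex $U$. Such a sequence is exact. If complete resolutions exist locally, $\mathcal S$ is cohesive. Plain sheaves are cohesive, too.

**Theorem 2.1** [LP, Theorem 2]. *If $X$ has an unconditional basis, $\Omega$ is pseudoconvex, and $\mathcal A$ is cohesive over $\Omega$, then $H^q(\Omega,\mathcal A)=0$ for $q\ge1$.*

Our subsheaves $\mathcal S$ will be of two kinds: the kernel of a matrix of holomorphic functions, and the sheaf $\mathcal J_Y$ of germs that vanish on an analytic set $Y$. Each has an obvious $F$-valued version $\mathcal S^F$, and $\mathbf{Hom}(\mathcal O^E,\mathcal S)\approx\mathcal S^{E^*}$. A holomorphic function $Y\to F$ is a section of $\mathcal O^F/\mathcal J_Y^F$.

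A *finite free resolution* will mean one of finite length, by free modules of finite rank.

**Proposition 2.2.** *Suppose $X$ has an unconditional basis, and $\mathcal S$ has a finite free resolution over $\Omega$ that for every $F$ induces an exact sequence*
$$0\to(\mathcal O^F)^{\oplus r_s}\to\cdots\to(\mathcal O^F)^{\oplus r_1}\to\mathcal S^F\to0 .$$
*Then $\mathcal S$ is cohesive, and $H^q(U,\mathcal S^F)=0$ for $q\ge1$ and pseudoconvex $U\subset\Omega$.*

*Proof.* Break the sequence into short exact sequences and work from the left. By Theorem 2.1 each image sheaf has no higher cohomology on $U$, so the sequence of sections over $U$ is exact. Taking $F=E^*$ shows that the resolution is complete. ∎

Let $\Lambda$ be a commutative ring, $M$ a $\Lambda$-module, and $I=(a_1,\dots,a_n)$ an ideal. Then $\operatorname{grade}(I,M)$ is $n-\max\{i:H_i(a;M)\ne0\}$, where $H_i$ is Koszul homology. It is $\infty$ if all $H_i$ vanish. We use the following facts from [BH, Section 9.1].

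- The grade is $0$ precisely when $I$ annihilates a nonzero element of $M$.
- Suppose $w_1,\dots,w_k\in I$ is *weakly regular* on $M$, meaning that each $w_i$ is injective on $M/(w_1,\dots,w_{i-1})M$. Then $\operatorname{grade}(I,M)=k+\operatorname{grade}(I,M/(w_1,\dots,w_k)M)$.

**Theorem 2.3** (Buchsbaum–Eisenbud, Northcott; [BH, Theorem 9.1.6]). *Let $C$ be a complex*
$$0\to\Lambda^{r_s}\xrightarrow{\varphi_s}\cdots\xrightarrow{\varphi_1}\Lambda^{r_0},$$
*and let $I_j$ be generated by the minors of $\varphi_j$ of size $r_j-r_{j+1}+\cdots\pm r_s$. For $M\neq0$, the complex $C\otimes M$ is exact in positive degrees if and only if $\operatorname{grade}(I_j,M)\ge j$ for $j=1,\dots,s$.*

Over a local ring, the class of modules with a finite free resolution is closed under direct summands. If it contains two terms of a short exact sequence, it contains the third. See [St].

Finally, let $\mathcal P$ be the graded ring of continuous polynomials on $X$. By [ESS, Theorem 1.2], a graded $\mathbb C$-algebra whose degree zero part is $\mathbb C$ is a polynomial ring, provided each nonzero homogeneous element of positive degree has nonzero image under some derivation of negative degree. Directional derivatives supply such derivations of $\mathcal P$. Hence:

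**Theorem 2.4.** *$\mathcal P$ is isomorphic to a polynomial ring over $\mathbb C$, in possibly infinitely many variables.*

## 3. The main results

For $V,f\in\mathbb C^3$ we write $V\cdot f=\sum V_if_i$.

**Theorem 3.1.** *If $\dim X=\infty$, there is a holomorphic $f\colon X\to\mathbb C^3$, bounded on bounded sets, whose sheaf of relations $\mathcal R=\{V\in\mathcal O^{\oplus3}:V\cdot f=0\}$ has the following properties. Here $\Omega$ is any open neighborhood of $0$.*

*(a) The stalk $\mathcal R_0$ is not finitely generated. Thus neither the sheaf $\mathcal O$ nor the ring $\mathcal O_0$ is coherent.*

*(b) $\Gamma(\Omega,\mathcal R)$ does not generate $\mathcal R_0$, and $\mathcal R|\Omega$ is not cohesive.*

*(c) Some entire function $g$ is of the form $V\cdot f$ near each point of $X$, but is not of this form with $V$ holomorphic on $\Omega$. Thus $H^1(\Omega,\mathcal R)\ne0$.*

**Theorem 3.2.** *If $\dim X=\infty$, every coherent sheaf over an open subset of $X$ is $0$, and $\mathcal O^F$ is flat only when $\dim F<\infty$.*

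We call an analytic set *irreducible of codimension two* if it has a dense open subset that is a connected submanifold of codimension two.

**Theorem 3.3.** *If $\dim X=\infty$, there is an irreducible analytic set $Y\subset X$ of codimension two, the common zero set of finitely many entire functions, with the following properties. Again $\Omega$ is any open neighborhood of $0$.*

*(a) The stalk $\mathcal J_{Y,0}$ is not finitely generated.*

*(b) $\Gamma(\Omega,\mathcal J_Y)$ does not generate $\mathcal J_{Y,0}$, and $\mathcal J_Y|\Omega$ is not cohesive.*

*(c) There is a holomorphic function on $Y$ whose restriction to $Y\cap\Omega$ has no holomorphic extension to $\Omega$. Thus $H^1(\Omega,\mathcal J_Y)\ne0$.*

Codimension two is the lowest possible, for the ideal sheaf of a hypersurface is locally principal [R]. When $X$ has an unconditional basis, Theorem 2.1 implies that no other analytic structure makes $\mathcal R$ or $\mathcal J_Y$ cohesive, either.

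**Theorem 3.4.** *Let $X$ be any Banach space.*

*(a) Each stalk $\mathcal O^F_z$ is flat over $\mathcal P$. The kernel of a polynomial matrix $\mathcal O^{\oplus p}\to\mathcal O^{\oplus q}$ has a finite free resolution over all of $X$.*

*(b) If $Y$ is the zero set of a finitely generated ideal $\mathfrak a\subset\mathcal P$, then $\mathcal J_Y^F=\sqrt{\mathfrak a}\,\mathcal O^F$, and $\mathcal J_Y$ has a finite free resolution over all of $X$.*

*(c) If $X$ has an unconditional basis, the sheaves resolved in (a) and (b) are cohesive. For pseudoconvex $\Omega$, every holomorphic $Y\cap\Omega\to F$ extends holomorphically to $\Omega$.*

A closed $\Sigma\subset\Omega$ has *infinite codimension* if, for every $z\in\Sigma$ and every $k$, some $k$-dimensional affine subspace meets $\Sigma$ in a set that has $z$ as an isolated point.

**Theorem 3.5.** *Let $\dim X=\infty$ and let $A\colon\mathcal O^{\oplus p}\to\mathcal O^{\oplus q}$ be a homomorphism over $\Omega$. Outside a closed set of infinite codimension, $\operatorname{Ker}A$ locally has finite free resolutions. If $X$ has an unconditional basis, $\operatorname{Ker}A$ is cohesive there.*

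Theorem 3.1 is proved in Section 5, Theorem 3.2 in Section 6, and Theorems 3.4(a) and 3.5 in Section 7. The statements on analytic and algebraic sets are proved in Section 8.

## 4. Preparation

This section is needed only in Sections 6–8. Weierstrass' preparation and division theorems hold in Banach spaces [R], and the proof of division by Cauchy integrals applies to $F$-valued germs as well. The elimination procedure below is the usual one, as in [R] and [Ma].

Let $\Lambda$ stand for either $\mathcal O_0$ or $\mathcal P$. Consider a decomposition $X=\mathbb C^k\oplus X_k$, with coordinates $\zeta_1,\dots,\zeta_k$ on $\mathbb C^k$. Put $X_i=\{\zeta_1=\dots=\zeta_i=0\}$ and let $z_i$ be the projection of $z$ to $X_i$. Let $\Lambda_i\subset\Lambda$ be the subring of elements independent of $\zeta_1,\dots,\zeta_i$.

A *chain* of length $k$ is a sequence of monic polynomials $w_i\in\Lambda_i[\zeta_i]$, $i=1,\dots,k$, of positive degree. When $\Lambda=\mathcal O_0$ we require them to be Weierstrass polynomials.

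**Lemma 4.1.** *A chain is weakly regular on $\Lambda$, and $\Lambda/(w_1,\dots,w_k)$ is free of finite rank over $\Lambda_k$. At each $z$ where the $w_i$ are defined, the chain is weakly regular on $\mathcal O_z^F$, and $\mathcal O_z/(w_1,\dots,w_k)$ is finite over $\mathcal O_{X_k,z_k}$.*

*Proof.* At $z$, each $w_i$ is a unit, or a unit times a Weierstrass polynomial centered at $z$. By division and induction, $\mathcal O^F_z/(w_1,\dots,w_i)\mathcal O^F_z$ is a finite, possibly empty, direct sum of copies of $\mathcal O^F_{X_i,z_i}$, as a module over $\mathcal O_{X_i,z_i}$. The nonzero germ $w_{i+1}\in\mathcal O_{X_i,z_i}$ acts injectively on this sum. The argument for $\Lambda$ is the same. ∎

**Lemma 4.2.** *A finitely generated proper ideal $I\subset\Lambda$ contains a chain of length $k=\operatorname{grade}(I,\Lambda)$, such that $I\cap\Lambda_k=0$.*

*Proof.* Suppose $I$ contains a chain of length $k\geq0$, and $0\ne v\in I\cap\Lambda_k$. Then $v$ is not a unit. For a suitable decomposition $X_k=\mathbb C\oplus X_{k+1}$ it is a unit times a monic, resp. Weierstrass, polynomial, and the chain can be continued. The length of a chain in $I$ is at most $\operatorname{grade}(I,\Lambda)<\infty$. So we eventually reach $I\cap\Lambda_k=0$.

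Let $Q=\Lambda/(w_1,\dots,w_k)$, and let $K$ be the field of fractions of $\Lambda_k$. Then $I$ generates a proper ideal in the finite dimensional $K$-algebra $Q\otimes K\supset Q$. It therefore annihilates a nonzero element of this algebra, and after clearing denominators a nonzero element of $Q$. Hence $\operatorname{grade}(I,Q)=0$ and $\operatorname{grade}(I,\Lambda)=k$. ∎

**Lemma 4.3.** *Let $C$ be a finite complex of free $\Lambda$-modules of finite rank, exact in positive degrees. Then its matrices define a complex $C\otimes\mathcal O^F_z$ that is exact in positive degrees, for every $F$. This holds for all $z\in X$ if $\Lambda=\mathcal P$, and for all $z$ in a neighborhood of $0$, independent of $F$, if $\Lambda=\mathcal O_0$.*

*Proof.* By Theorem 2.3 and Lemma 4.2, each $I_j$ is the unit ideal or contains a chain of length $j$. By Lemma 4.1, $\operatorname{grade}(I_j\mathcal O_z,\mathcal O_z^F)\ge j$. Now apply Theorem 2.3 over $\mathcal O_z$. ∎

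The next lemma is a form of the inductive step in Oka's proof.

**Lemma 4.4.** *Let $\mathcal A$ be finitely presented near $0$. Over a neighborhood of $0$ there is an exact sequence*
$$0\to\mathcal O^{\oplus r}\to\mathcal A\to\mathcal B\to0,\qquad r\ge0,$$
*with $\mathcal B$ finitely presented and annihilated by a holomorphic function $w$, whose germs are nonzero.*

*If $w(0)=0$, we can take $X=\mathbb C\oplus X'$, the neighborhood $\Delta\times U'$ with $\Delta$ a disc, and $w$ a Weierstrass polynomial with all roots in $\Delta$. The direct image $\mathcal A'$ of $\mathcal B$ on $U'$ is then finitely presented, and*
$$\mathcal A'_{z'}=\bigoplus_{w(\zeta,z')=0}\mathcal B_{(\zeta,z')} .\tag{4.1}$$

*Proof.* Present $\mathcal A$ over a ball as the cokernel of a $q\times p$ matrix of generic rank $\rho$. Let $w\not\equiv0$ be a $\rho\times\rho$ minor, with $w=1$ if $\rho=0$. Map $\mathcal O^{\oplus r}$, $r=q-\rho$, to $\mathcal A$ using the basis vectors that belong to the rows not involved in $w$.

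This map is injective, because a vector annihilated by the $\rho$ rows of $w$ is annihilated by all rows. Its cokernel $\mathcal B$ is presented by those $\rho$ rows, and $w\mathcal B=0$ by Cramer's rule.

After preparing $w$, Weierstrass division shows that the direct image of $\mathcal O/w\mathcal O$ is free of rank $\deg w$, and that its stalk at $z'$ is the sum of the stalks at the roots of $w(\cdot,z')$. Since $\mathcal B$ is the cokernel of a matrix over $\mathcal O/w\mathcal O$, the rest follows. ∎

## 5. Three entire functions

Let $\dim X=\infty$. By Mazur's theorem $X$ contains a normalized basic sequence. Extend its coefficient functionals by the Hahn–Banach theorem and rescale. We obtain linear forms $t,x_1,y_1,x_2,y_2,\dots$ of norm $\le1$, and a bounded sequence of vectors biorthogonal to them. Let $e$ be the vector that corresponds to $t$, and $D_r=\{\zeta e:|\zeta|\le r\}$. Put
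$$m_n=n!,\qquad \varepsilon_n=n^{-4m_n},\qquad p_1=0,\qquad p_n=(nt)^{2m_n}\quad(n\ge2).$$

We want entire functions $\mathbf f_n\colon X\to\mathbb C^3$, $n\geq 1$, such that
$$\begin{gathered}\mathbf f_n=(x_n^3+p_ny_n^3,\ y_n^3,\ h_n),\qquad h_n=a_nx_n^2+b_nx_ny_n+c_ny_n^2,\\ (a_n,b_n,c_n)=\varepsilon_{n+1}\mathbf f_{n+1}.\end{gathered}\tag{5.1}$$
This prescribes $a_n$ and $b_n$. Since $\varepsilon_np_n=(t/n)^{2m_n}$ for $n\geq2$, they are bounded on each ball, uniformly in $n$. The remaining condition is met by
$$h_n=\sum_{j\ge n}(a_jx_j^2+b_jx_jy_j)\prod_{n\le i<j}\varepsilon_{i+1}y_i^2 .$$
This series converges uniformly on each ball, with a bound independent of $n$. So the $c_n$ are also uniformly bounded on each ball. Note that $a_n,b_n,c_n$ depend only on $t$ and on $x_j,y_j$ with $j>n$, and that they vanish when these $x_j,y_j$ do.

The function of Theorem 3.1 is $f=\mathbf f_1$.

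We first pass from level $n+1$ to level $n$, dropping the index $n$ from $x,y,a,b,c$. For a triple $u=(u_1,u_2,u_3)$ put
$$U=u_1y^2+u_2xy+u_3x^2,\quad P=u_3ax+(u_2a+u_3b)y,\quad Q=(u_1b+u_2c)x+u_1cy .$$
Multiplying out gives $Uh_n=x^2y^2(u_1a+u_2b+u_3c)+Px^3+Qy^3$. Hence $\iota_nu=(-P,\ p_nP-Q,\ U)$ satisfies
$$(\iota_nu)\cdot\mathbf f_n=\varepsilon_{n+1}x_n^2y_n^2\;u\cdot\mathbf f_{n+1}.\tag{5.2}$$

For $n\ge2$ define entire functions
$$A_n=\iota_1\cdots\iota_{n-1}(y_n^3,-x_n^3,0),\qquad B_n=\iota_1\cdots\iota_{n-1}(0,y_n^3,0),$$
$$\sigma_n=y_n^6\prod_{j<n}\varepsilon_{j+1}x_j^2y_j^2 .$$
By (5.2),
$$A_n\cdot f=p_n\sigma_n,\qquad B_n\cdot f=\sigma_n,\qquad R_n:=A_n-p_nB_n\in\Gamma(X,\mathcal R).\tag{5.3}$$
On the ball of radius $s\ge1$ we have $|\iota_ju|\le C_s(js)^{2m_j}|u|$. Also $\sum_{j<n}m_j\log(js)=o(m_n)$. Therefore, uniformly on each ball,
$$|A_n|,\ |B_n|\le e^{o(m_n)},\qquad|\sigma_n|\le\varepsilon_ne^{o(m_n)} .\tag{5.4}$$

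To pass in the other direction we use Taylor series. Let $S_n$ be the ring of all formal power series in $t$ and $x_j,y_j$, $j\ge n$. It is an integral domain, and $S_n=S_{n+1}[[x_n,y_n]]$. Restricting a germ to the spans of finitely many of our vectors defines its Taylor series. This gives a ring homomorphism $\mathcal O_0\to S_1$, which we suppress from the notation.

For $V\in S_n^3$ let $\pi_nV\in S_{n+1}^3$ consist of the coefficients of $y_n^2,\ x_ny_n,\ x_n^2$ in $V_3$. Then $\pi_n\iota_nu=u$ for $u\in S_{n+1}^3$.

For $V\in S_1^3$ and $n\ge2$, expand the first two entries of $\pi_{n-1}\cdots\pi_1V$ in monomials in all the $x_j,y_j$. Let $\lambda_n(V),\mu_n(V)\in\mathbb C[[t]]$ be the respective coefficients of the monomial $y_n^3$. In other words, $\lambda_n(V)$ and $\mu_n(V)$ are the coefficients in $V_3$ of
$$(x_1\cdots x_{n-2})^2\,y_{n-1}^2\,y_n^3\qquad\text{and}\qquad(x_1\cdots x_{n-2})^2\,x_{n-1}y_{n-1}\,y_n^3 .\tag{5.5}$$
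Finally, let $\nu_n(V)\in\mathbb C$ be the constant term of $\lambda_n(V)$.

**Lemma 5.1.** *(a) For $n,k\geq2$ we have $\lambda_n(A_k)=\mu_n(B_k)=\delta_{nk}$ and $\lambda_n(B_k)=0$. In particular $\nu_n(R_k)=\delta_{nk}$.*

*(b) If $V\in S_1^3$, $V\cdot f=0$, and $\phi\in S_1$, then*
$$\mu_n(V)=-p_n\lambda_n(V),\qquad\nu_n(\phi V)=\phi(0)\,\nu_n(V).$$

*Proof.* (a) The case $k=n$ follows from $\pi_j\iota_j=\mathrm{id}$. If $k<n$, then $\pi_{n-1}\cdots\pi_1$ annihilates $A_k$ and $B_k$, because $\pi_k$ annihilates triples whose third entry is $0$. If $k>n$, it sends them to triples of the form $\iota_nu$. The first two entries of these are in the ideal $(a_n,b_n,c_n)$, so do not contain the monomial $y_n^3$.

(b) Suppose $W\in S_n^3$ and $W\cdot\mathbf f_n=0$, and again drop the index $n$ from $x,y,a,b,c$. Then $W_3h_n\in(x^3,y^3)$. Comparing coefficients of $x^2y^2$ gives $(\pi_nW)\cdot\mathbf f_{n+1}=0$.

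Write $W_3=\alpha+\beta x+\gamma y+\cdots$ with coefficients in $S_{n+1}$. The coefficients of $xy$, $x^2y$, $xy^2$ in $W_3h_n$ give
$$\alpha b=0,\qquad\beta b+\gamma a=0,\qquad\beta c+\gamma b=0 .$$
Here $b^2-ac\ne0$, since setting $x_j=y_j=0$ for $j\geq n+2$ kills $c$ but not $b$. Hence $\alpha=\beta=\gamma=0$. It follows that for $\phi\in S_n$,
$$\pi_n(\phi W)=\phi|_{x=y=0}\ \pi_nW .$$

By induction, $W=\pi_{n-1}\cdots\pi_1V$ satisfies $W\cdot\mathbf f_n=0$, and multiplying $V$ by $\phi$ multiplies $W$ by the restriction of $\phi$ to $x_j=y_j=0$, $j<n$. Now set $x_j=y_j=0$ for $j>n$ as well. Then $h_n$ becomes $0$, and
$$W_1(x^3+p_ny^3)+W_2y^3=0\quad\text{in }\mathbb C[[t,x,y]].$$
So $W_1=\psi y^3$ and $W_2=-\psi(x^3+p_ny^3)$ for some $\psi\in\mathbb C[[t,x,y]]$. Thus $\lambda_n(V)=\psi(t,0,0)$ and $\mu_n(V)=-p_n\psi(t,0,0)$. Multiplying $V$ by $\phi$ multiplies $\psi$ by a restriction of $\phi$, and both formulas follow. ∎

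**Lemma 5.2.** *If $V\colon\Omega\to\mathbb C^3$ is holomorphic and $D_r\subset\Omega$, then the coefficient of $t^k$ in $\mu_n(V)$ has modulus at most $r^{-k}e^{o(m_n)}$, uniformly in $k$.*

*Proof.* $V$ is bounded on a uniform neighborhood of the compact set $D_r$. For some $\eta>0$ and all $n$, this neighborhood contains the polydisc $|t|\le r$, $|x_j|,|y_j|\le\eta/n$ ($j\le n$) in the span of the corresponding $2n+1$ vectors. The monomials (5.5) have degree $2n+1$. So Cauchy's estimate gives the bound $\mathrm{const}\,(n/\eta)^{2n+1}r^{-k}$. ∎

**Lemma 5.3.** *Given an open $\Omega\ni0$, let $M\subset\mathcal R_0$ be generated by all germs $\Phi u$, where $E$ is any Banach space, $u\in\mathcal O_0^E$, and $\Phi\colon\Omega\to\operatorname{Hom}(E,\mathbb C^3)$ is holomorphic with $\Phi\cdot f=0$. Then $M\ne\mathcal R_0$.*

*Proof.* Choose $0<\rho<r$ with $D_r\subset\Omega$. If $V\in\Gamma(\Omega,\mathcal R)$, then by Lemma 5.1(b) the coefficient of $t^{2m_n}$ in $\mu_n(V)$ is $-n^{2m_n}\nu_n(V)$. By Lemma 5.2,
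$$|\nu_n(V)|\le(nr)^{-2m_n}e^{o(m_n)} .\tag{5.6}$$

As $\nu_n$ is a single Taylor coefficient, in computing $\nu_n(\Phi u)$ we may replace $u$ by a finite part $\sum_\omega\omega u_\omega$ of its Taylor series. Here the $\omega$ are monomials and $u_\omega\in E$. Each $\Phi u_\omega$ is a section of $\mathcal R$ over $\Omega$, so Lemma 5.1(b) gives $\nu_n(\Phi u)=\nu_n(\Phi\,u(0))$. Consequently every element of $M$ satisfies (5.6).

On the other hand, by (5.4) the series
$$R=\sum_{n\ge2}(n\rho)^{-2m_n}R_n=\sum_{n\ge2}(n\rho)^{-2m_n}A_n-\sum_{n\ge2}(t/\rho)^{2m_n}B_n$$
converges locally uniformly where $|t|<\rho$. Its germ is in $\mathcal R_0$, and $\nu_n(R)=(n\rho)^{-2m_n}$ violates (5.6). ∎

*Proof of Theorem 3.1.* (a) By Lemma 5.1(b), the map $\nu=(\nu_n)_{n\ge2}$ sends any finitely generated submodule of $\mathcal R_0$ onto a finite dimensional space of sequences. But the sequences $\nu(R_k)$ are linearly independent. Therefore

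(5.7) *no finitely generated submodule of $\mathcal R_0$ contains all the $R_k$.*

(b) The module $M$ of Lemma 5.3 contains the germs of all sections over $\Omega$, whence the first claim. A complete resolution near $0$ would give a plain epimorphism $\mathcal O^E\to\mathcal R$ over some neighborhood of $0$. This contradicts Lemma 5.3 for that neighborhood.

(c) Choose $0<\rho<r$ with $D_r\subset\Omega$, and put
$$g=\sum_{n\ge2}(t/\rho)^{m_n}\sigma_n,\qquad V^+=\sum_{n\ge2}(t/\rho)^{m_n}B_n,\qquad V^-=\sum_{n\ge2}(n^2\rho t)^{-m_n}A_n .\tag{5.8}$$
By (5.4), $g$ is entire, $V^+$ is holomorphic where $|t|<\rho$, and $V^-$ is holomorphic where $t\ne0$. These two open sets cover $X$, and $V^\pm\cdot f=g$ by (5.3).

Suppose $V$ is holomorphic on $\Omega$ and $V\cdot f=g$, even just near $0$. Then $V-V^+\in\mathcal R_0$. By Lemma 5.1,
$$\mu_n(V)-(t/\rho)^{m_n}=\mu_n(V-V^+)$$
is divisible by $t^{2m_n}$. So the coefficient of $t^{m_n}$ in $\mu_n(V)$ is $\rho^{-m_n}$. This contradicts Lemma 5.2.

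Thus $g$ is a section over $\Omega$ of the ideal sheaf $\mathcal O^{\oplus3}\cdot f$ that does not lift to $\mathcal O^{\oplus3}$, and $H^1(\Omega,\mathcal R)\ne0$. ∎

The proof of (a) was formal. It also shows that the full power series ring $S_1$ is not coherent, although its subring of series of bounded degree is a polynomial ring [ESS].

## 6. Coherence and flatness

*Proof of Theorem 3.2.* We start with flatness. Let $\dim F=\infty$. Choose $v_n\in F$ with biorthogonal functionals $v_n^*$, the $v_n$ so small that $\sum_{n\geq 2} R_nv_n$ converges uniformly on each ball. The sum is an $F$-valued relation of $f$. If $\mathcal O_0^F$ were flat, its germ would be a finite sum $\sum V^k\phi_k$ with $V^k\in\mathcal R_0$ and $\phi_k\in\mathcal O_0^F$. Applying $v_n^*$ gives $R_n=\sum(v_n^*\phi_k)V^k$ for all $n$, contrary to (5.7).

Now suppose $\mathcal A$ is coherent and, say, $\mathcal A_0\ne0$. Then $\mathcal A$ is finitely presented near $0$, and we apply Lemma 4.4. If $r=0$, then $\mathcal A=\mathcal B$ and $w(0)=0$. In this case we apply the lemma again to $\mathcal A'$, and we continue in this way as long as $r=0$.

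After $k$ such steps we have a chain $w_1,\dots,w_k$ that annihilates $\mathcal A$, and a finitely presented sheaf $\mathcal A^{(k)}$ near $0\in X_k$. By (4.1), each stalk of $\mathcal A^{(k)}$ is a finite direct sum of stalks of $\mathcal A$. Also, $0$ is an isolated point of $\mathbb C^k\cap\operatorname{supp}\mathcal A$. But $\operatorname{supp}\mathcal A$ is the zero set of finitely many minors of a presentation, and $k$ cannot exceed their number.

Hence at some stage $r>0$. Then $\mathcal A^{(k)}$ is free of rank $r$ off the zero set of the corresponding $w$. A direct summand of a free module of finite rank over a local ring is free. So there is a point $z$ such that $\mathcal A_z$ is free, of finite rank $r'>0$, over $\mathcal O'=\mathcal O_{X_k,z_k}$.

Take the function $f$ of Theorem 3.1 on the infinite dimensional space $X_k$, translated to $z_k$, and regard it as a function on $X$. The kernel of
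$$\mathcal A^{\oplus3}\ni V\mapsto V\cdot f\in\mathcal A$$
is coherent, so its stalk $N$ at $z$ is finitely generated over $\mathcal O_z/(w_1,\dots,w_k)$. By Lemma 4.1, $N$ is finitely generated over $\mathcal O'$. But as an $\mathcal O'$-module $N\approx\mathcal R_0^{\oplus r'}$, which contradicts Theorem 3.1(a). ∎

## 7. Finite free resolutions

*Proof of Theorem 3.4(a).* By Theorem 2.4, the entries of a matrix $A$ over $\mathcal P$ lie in a subring $\mathcal P^0$ generated by finitely many of the variables, and $\mathcal P$ is free over $\mathcal P^0$. By Hilbert's syzygy theorem and the Quillen–Suslin theorem, the kernel of $A$ over $\mathcal P^0$ has a finite free resolution. Tensoring with $\mathcal P$ gives an exact sequence
$$0\to\mathcal P^{r_s}\to\cdots\to\mathcal P^{r_2}\to\mathcal P^p\xrightarrow{A}\mathcal P^q .\tag{7.1}$$
By Lemma 4.3 it stays exact when tensored with any $\mathcal O_z^F$. Thus $\operatorname{Tor}_1^{\mathcal P}(M,\mathcal O_z^F)=0$ for every finitely presented $M$, which is flatness. The case $F=\mathbb C$ gives the resolution of $\operatorname{Ker}A$. ∎

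*Proof of Theorem 3.5.* For a finitely presented sheaf $\mathcal A$, let $\Sigma(\mathcal A)$ be the set of $z$ such that $\mathcal A_z$ has no finite free resolution.

Take $\mathcal A=\operatorname{Coker}A$. If $z\notin\Sigma(\mathcal A)$, then $(\operatorname{Ker}A)_z$ also has a finite free resolution. So there is an exact sequence like (7.1) over $\mathcal O_z$. By Lemma 4.3 it stays exact near $z$, also on $F$-valued germs. Hence $\Sigma(\mathcal A)$ is closed. In view of Proposition 2.2, it only remains to show that its codimension is infinite.

We work near $0$, in the notation of Lemma 4.4. Where $w\ne0$ the sheaf $\mathcal A$ is free, so we may assume $w(0)=0$. We claim that on $\Delta\times U'$
$$\Sigma(\mathcal A)\subset\{(\zeta,z'):w(\zeta,z')=0,\ z'\in\Sigma(\mathcal A')\}.\tag{7.2}$$

Let $z$ be a zero of $w$ that lies over $z'\notin\Sigma(\mathcal A')$. Write $\mathcal O'=\mathcal O_{X',z'}$ and $B=\mathcal B_z$. By (4.1), $B$ has a finite free resolution over $\mathcal O'$. A chain on $X'$ is also a chain on $X$, so the proof of Lemma 4.3 shows that this resolution stays exact when tensored with $\mathcal O_z$. Thus $N=\mathcal O_z\otimes_{\mathcal O'}B$ has a finite free resolution over $\mathcal O_z$.

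Let $\zeta$ act on the first factor of $N$, and let $T$ denote the action of $\zeta$ on the second. Let $v\in\mathcal O'[\zeta]$ be the Weierstrass factor of $w$ at $z$. Since $v(T)=0$, multiplication by $v(\zeta)$ on $N$ is the product of $\zeta-T$ and an operator that commutes with it.

By Weierstrass division, $v\colon\mathcal O_z\to\mathcal O_z$ is a split monomorphism of $\mathcal O'$-modules. So $v(\zeta)$ is injective on $N$, and hence so is $\zeta-T$. The cokernel of $\zeta-T$ is annihilated by $v$, and therefore equals
$$\bigl(\mathcal O'[\zeta]/(v)\bigr)\otimes_{\mathcal O'[\zeta]}B=B .$$
The exact sequences
$$0\to N\to N\to B\to0,\qquad 0\to\mathcal O_z^{\oplus r}\to\mathcal A_z\to B\to0$$
now show that $z\notin\Sigma(\mathcal A)$. This proves (7.2).

Finally we show, by induction on $k$ and for all infinite dimensional spaces and finitely presented sheaves at once, that some $k$-dimensional subspace $L$ satisfies $L\cap\Sigma(\mathcal A)\subset\{0\}$ near $0$. For $k=0$ there is nothing to prove. If $L'\subset X'$ works for $\mathcal A'$, then by (7.2) $L=\mathbb C\oplus L'$ works for $\mathcal A$, because $w(\zeta,0)$ vanishes only at $\zeta=0$. ∎

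## 8. Application. Analytic and algebraic subsets

The set of Theorem 3.3 is the affine cone over the blow-up along $f$.

*Proof of Theorem 3.3.* Write $X=Z\oplus\mathbb C^3$, with points $(z,\ell)$, and carry out the construction of Section 5 in $Z$. Let $\hat Y\subset\mathbb C^8$ be the closure of the set of points
$$\bigl(x,y,a,b,c,\ sx^3,\ sy^3,\ s(ax^2+bxy+cy^2)\bigr),\qquad x,y,a,b,c,s\in\mathbb C .$$
It is an irreducible algebraic variety of dimension $6$. Define
$$\Psi(z,\ell)=(x_1,y_1,a_1,b_1,c_1,\ell),\qquad Y=\Psi^{-1}\hat Y,\qquad H=\{x_1=y_1=0\}\subset X .$$
Then $Y$ is the zero set of finitely many entire functions, and it contains all points $(z,sf(z))$. Moreover
$$Y\setminus H=\{(z,sf(z)):s\in\mathbb C,\ (x_1(z),y_1(z))\ne(0,0)\},$$
which is a connected submanifold of codimension two.

We claim that $Y\setminus H$ is dense in $Y$. Otherwise $Y\subset H$ near some $\xi\in Y$. Let $L\ni\xi$ be a finite dimensional affine subspace on which $x_1,y_1$ are independent. Since $\hat Y$ has pure codimension two in $\mathbb C^8$, the set $Y\cap L=(\Psi|L)^{-1}\hat Y$ has codimension at most two in $L$ at $\xi$. So it contains an open piece of $H\cap L$, hence all of $H\cap L$. Varying $L$ we get $H\subset Y$.

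However, on the span of the vectors that correspond to $x_2,y_2,x_3$ we have
$$(a_1,b_1,c_1)=\varepsilon_2\,(x_2^3,\ y_2^3,\ \varepsilon_3x_2^2x_3^3).$$
So $\Psi(H)$ has interior points in the $6$-dimensional subspace $\{x=y=0\}\subset\mathbb C^8$. By irreducibility $\hat Y$ would coincide with this subspace, which it does not. This proves the claim, and $Y$ is irreducible of codimension two.

For a holomorphic function or germ $G(z,\ell)$, put $DG=(\partial G/\partial\ell)(z,0)$. If $G$ vanishes on $Y$, then $G(z,sf(z))=0$. Therefore
$$G(z,0)=0,\qquad DG\cdot f=0,\qquad D(\phi G)=\phi(z,0)\,DG .\tag{8.1}$$
Conversely, if $V$ is a section of $\mathcal R$ over an open $U\subset Z$, then $V\cdot\ell$ vanishes on $Y\setminus H$ over $U$. By density it vanishes on $Y$ over $U$, and $D(V\cdot\ell)=V$. Thus $D\colon\mathcal J_{Y,0}\to\mathcal R_0$ is onto, and by (8.1) it takes generators to generators. This gives (a), as well as the first claim in (b), by Theorem 3.1.

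Suppose a holomorphic $\Phi\colon\Omega'\to E^*$, defined on a neighborhood $\Omega'$ of $0$, induced an epimorphism onto $\mathcal J_Y|\Omega'$. As in (8.1), $D\Phi\cdot f=0$ on $\Omega'\cap Z$, and $D(\Phi u)=(D\Phi)\,u(\cdot,0)$. These germs would exhaust $\mathcal R_0$, contrary to Lemma 5.3. So $\mathcal J_Y|\Omega$ is not cohesive.

For (c), take $g$ and $V^\pm$ from (5.8), constructed for the set $\Omega\cap Z$. Where both are defined, $V^+-V^-$ is a section of $\mathcal R$. So $V^+\cdot\ell$ and $V^-\cdot\ell$ agree on $Y$ there, and together they define a holomorphic function on all of $Y$. If $G\in\mathcal O(\Omega)$ extended it, then $G-V^+\cdot\ell\in\mathcal J_{Y,0}$. By (8.1), $DG\cdot f=V^+\cdot f=g$ near $0$. Since $DG$ is holomorphic on $\Omega\cap Z$, this was ruled out in the proof of Theorem 3.1(c). ∎

*Proof of Theorem 3.4(b), (c).* The ideal $\mathfrak a$ is extended from a subring $\mathcal P^0$ as in Section 7. Hence $\sqrt{\mathfrak a}$ is finitely generated, and is a finite intersection of finitely generated primes. By flatness, extension to $\mathcal O_z^F$ commutes with finite intersections of ideals. So to prove $\mathcal J_Y^F=\sqrt{\mathfrak a}\,\mathcal O^F$ we may assume that $\mathfrak a=\mathfrak p$ is prime. The inclusion $\mathfrak p\,\mathcal O^F\subset\mathcal J_Y^F$ is clear.

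By Lemmas 4.1 and 4.2 there is a decomposition $X=\mathbb C^k\oplus X_k$ such that $\mathcal P/\mathfrak p$ is a finite extension of the ring $\mathcal P_k$ of polynomials on $X_k$. Let $K$ be the field of fractions of $\mathcal P_k$, and $v_i$ the minimal polynomial over $K$ of the class of $\zeta_i$. By Theorem 2.4, $\mathcal P_k$ is integrally closed. So $v_i\in\mathfrak p\cap\mathcal P_k[\zeta_i]$, and its discriminant is not zero.

The algebra $K[\zeta]/(v_1,\dots,v_k)$ is a product of fields, in which $\mathfrak p$ generates a maximal ideal. Take the idempotent that belongs to this maximal ideal's residue field and clear its denominators. Since $\mathcal P/(v_1,\dots,v_k)$ is free over $\mathcal P_k$, we obtain
$$\theta\in\mathcal P\setminus\mathfrak p,\qquad\theta\mathfrak p\subset(v_1,\dots,v_k).$$
Thus $\theta$ vanishes on $Y'\setminus Y$, where $Y'=\{v_1=\dots=v_k=0\}$.

Let $z\in Y$ and $u\in\mathcal J^F_{Y,z}$. Then $\theta u$ vanishes on $Y'$. Divide it successively by the Weierstrass factors of the $v_i$ at $z$, of degrees $d_i$. The remainder is a polynomial in $\zeta$, of degree $<d_i$ in $\zeta_i$, with coefficients in $\mathcal O^F_{X_k,z_k}$. Over each point near $z_k$ where the discriminants are nonzero, it vanishes on a $d_1\times\dots\times d_k$ grid. Hence the remainder is $0$, and $\theta u\in\mathfrak p\,\mathcal O_z^F$.

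Multiplication by $\theta$ is injective on $\mathcal P/\mathfrak p$, and by flatness also on $\mathcal O_z^F/\mathfrak p\,\mathcal O_z^F$. Therefore $u\in\mathfrak p\,\mathcal O_z^F$. At points $z\notin Y$ both stalks equal $\mathcal O_z^F$.

For general $\mathfrak a$, apply (7.1) to a row of generators of $\sqrt{\mathfrak a}$. We obtain a finite free resolution of $\mathcal J_Y$ that induces a resolution of each $\mathcal J_Y^F$. This completes (b). Proposition 2.2 now applies to this resolution and to the one in (a), and gives cohesion. It also gives $H^1(\Omega,\mathcal J_Y^F)=0$ for pseudoconvex $\Omega$, which is the extension property. ∎

In the terminology of [LP] and [L2], in a space with an unconditional basis every set defined by finitely many polynomials is therefore a subvariety, with the ideal system of germs that vanish on it. The set of Theorem 3.3 is not. We have not determined which transcendental sets of finite codimension are, nor whether the higher cohomology of a finitely presented sheaf must vanish over a ball in Hilbert space.
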